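\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\C\mathrm{P}}
\newcommand{\sphere}[1]{\mathbb{S}^{#1}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ud}{\mathrm{d}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The Berger conjecture in dimensions at most seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
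We show that if all the geodesics of a closed simply connected Riemannian manifold of dimension at most seven are closed, then they have the same prime length. The new cases are the three-sphere and the manifolds homotopy equivalent to $\CP^2$ or $\CP^3$. Together with theorems of Gromoll--Grove and Radeschi--Wilking, this proves Berger's conjecture for all spheres and in all odd dimensions. We treat the geodesic flow as a periodic Reeb flow. For the three-sphere the obstruction is a spectral selector confined to the lattice of periods. For the projective spaces it is the action of time reversal on the orientations of the negative bundles.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric on a closed connected manifold is called \emph{Besse} if all its geodesics are closed, and \emph{Zoll} if moreover its prime closed geodesics have the same length. Round lens spaces show that the two notions differ. Berger conjectured that they agree on simply connected manifolds (see \cite{Besse,RW}).

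By theorems of Bott, Samelson and McCleary \cite{Besse,McCleary}, a simply connected Besse manifold has the integral cohomology ring of a compact rank one symmetric space. Gromoll and Grove \cite{GG} proved the conjecture for $\sphere{2}$. Radeschi and Wilking \cite{RW} proved it for manifolds homeomorphic to $\sphere{n}$ with $n\geq4$. To our knowledge no other case was known. In this paper we treat the remaining sphere and the first two projective cases.

\subsection{The three-sphere}

\begin{thm}\label{thm:sphere}
Every Besse metric on $\sphere{3}$ is Zoll.
\end{thm}

We will show that on a counterexample the exceptional orbits of the geodesic flow fill a single lens space, so that the periods form a lattice $\frac1m\Z$. A spectral selector is then trapped in $(\frac1m,\frac2m]$. It must therefore equal $\frac2m$, and we exclude this value by doubling loops.

\subsection{Complex projective spaces}

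\begin{thm}\label{thm:projective}
Every Besse metric on a closed manifold homotopy equivalent to $\CP^2$ or $\CP^3$ is Zoll.
\end{thm}

By the cohomological restriction above, a simply connected Besse manifold of odd dimension is a homotopy sphere, hence a topological sphere. In dimension at most seven the only other homotopy types are $\CP^2$ and $\CP^3$. With \cite{GG,RW} we obtain the following.

\begin{cor}
Berger's conjecture holds for all spheres, in every odd dimension, and in every dimension at most seven.
\end{cor}

\begin{rem}\
\begin{enumerate}
\item We do not prove the conjecture for the cohomology types of $\CP^d$ with $d\geq4$, of $\mathbb{H}\mathrm{P}^d$ with $d\geq2$, or of the Cayley plane.
\item Reversibility is essential: Katok's non-reversible Finsler metrics with rational parameters give counterexamples \cite{Ziller}.
\item The periods and indices that we exclude at the end of the proof of Theorem \ref{thm:sphere} are those of the periodic Reeb flow on the Brieskorn manifold $\Sigma(2m,2,2,2)\simeq\sphere{2}\times\sphere{3}$. Uebele \cite{Uebele} distinguished these contact manifolds by symplectic homology modulo $2$. Our last step is a loop space counterpart of his result.
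\end{enumerate}
\end{rem}

\subsection{Discussion}

The scheme of the proof of Theorem \ref{thm:sphere} resembles that of Arlove's work on contact non-squeezing \cite{Arlove}, which builds on \cite{Givental,Sandon} (see also \cite{FPR}). There a spectral selector, defined by a cohomological index modulo a prime, is rounded to the lattice of periods of a periodic Reeb flow and then estimated from both sides. Selectors are also compared along cyclic coverings. Here similar steps constrain the periodic flow itself. No theorem of \cite{Arlove} is needed, because our selectors are min--max values of the energy, like those studied for Besse flows in \cite{GGM}.

Our main debt is to \cite{RW}. The parity of the indices of a Besse metric is due to Wilking \cite{Wilking}. The orientability of the negative bundles, the rational perfectness of the energy, and the use of an index gap and of the torsion carried by iterates are due to Radeschi and Wilking. We reprove what we need, since we have to follow the action of time reversal. The comparison between the index form and a first order operator goes back to \cite{Duistermaat}, and the twist of orientations that it involves is familiar from \cite{Atiyah,Abouzaid}. What we add is the sign in Theorem \ref{thm:critical}(2), the resulting formula \eqref{eq:T}, and the arguments of Sections \ref{sec:sphere} and \ref{sec:projective}.

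\subsection*{Organization of the paper}
Section \ref{sec:selectors} fixes conventions, defines the selectors and states the properties of the critical manifolds (Theorem \ref{thm:critical}). From these we deduce Theorem \ref{thm:sphere} in Section \ref{sec:sphere} and Theorem \ref{thm:projective} in Section \ref{sec:projective}. Sections \ref{sec:index} and \ref{sec:cohomology} prove Theorem \ref{thm:critical}.

\section{Spectral selectors for periodic geodesic flows}\label{sec:selectors}

\subsection{Conventions and definition}

Throughout, $M$ is a Besse manifold of dimension $n=r+1$ which is homotopy equivalent to $M_0\in\{\sphere{3},\CP^2,\CP^3\}$. We put $(\iota,I_0)=(2,2)$ for $\sphere{3}$ and $(\iota,I_0)=(1,d)$ for $\CP^d$. Thus $r+\iota=2I_0$, and $\iota$ is the index of the prime geodesics of the standard metric on $M_0$.

Let $Y$ be the unit tangent bundle, $\alpha$ its contact form and $\xi=\ker\alpha$. The geodesic flow $\phi^t$ is the Reeb flow of $\alpha$, and it is periodic by Wadsley's theorem \cite{Wadsley}. We rescale so that it is an effective action of $\T=\R/\Z$. The metric is Zoll exactly when this action is free.

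The involution $\sigma(v)=-v$ satisfies $\sigma^*\alpha=-\alpha$ and $\sigma\phi^t=\phi^{-t}\sigma$. Each $\sigma\phi^t$ is conjugate to $\sigma$, so $\sigma$ acts freely on $Y/\T$. Averaging a metric on $\xi$ and taking a polar decomposition gives a $\ud\alpha$-compatible complex structure $J$ for which $\phi^t$ is unitary and $\sigma$ is antilinear.

Let $\Lambda$ be the space of $W^{1,2}$-loops $\T\to M$. The group $\T$ acts on it by rotation, and $\sigma$ acts by time reversal. We write $\Lambda^{\leq\ell}$ and $\Lambda^{<\ell}$ for the sublevel sets of $(\int|\dot\gamma|^2)^{1/2}$, so that $\Lambda^{\leq0}=M$. The $a$-fold iteration is denoted by $\rho_a:\Lambda^{\leq\ell}\to\Lambda^{\leq a\ell}$.

The critical set at a level $\ell>0$ is identified with $\fix\phi^\ell$. The \emph{spectrum} is the discrete set of levels where it is not empty. A \emph{critical manifold} is a pair $(C,\ell)$ with $C$ a component of $\fix\phi^\ell$. Since $\phi^\ell$ has finite order, $C$ is a contact submanifold and is nondegenerate in the sense of Bott. We write $\dim C=2k_C+1$. Crossing the level $\ell$ attaches equivariantly the disk bundles of the negative bundles $N\to C$ \cite{Klingenberg}.

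\begin{definition}
Let $G\subset\T$ be a closed subgroup and let $\kappa\in H^*_G(\Lambda,M)$ be a nonzero class. Its \emph{spectral selector} is
\[c(\kappa)=\inf\{\ell\ |\ \kappa\text{ has nonzero image in }H^*_G(\Lambda^{\leq\ell},M)\}.\]
\end{definition}

By the deformation lemma, $c(\kappa)$ belongs to the spectrum when it is finite.

Put $A_C=H^*(C/\T;\Q)=H^*_\T(C;\Q)$. This ring satisfies Poincar\'e duality. The generator $u$ of $H^2(B\T)$ gives a nonzero multiple of $[\ud\alpha]$, so $u^{k_C}\neq0$ in $A_C$. We call $C$ \emph{invariant} if $\sigma C=C$. In that case $k_C\geq1$ and $\sigma^*u=-u$. We set
\[P_C(z)=\sum_i\dim A_C^{2i}\,z^i,\qquad T_C(z)=\sum_i(-1)^i\tr(\sigma|A_C^{2i})\,z^i,\]
the second only for invariant $C$. Both polynomials are palindromic by duality.

In degrees at most $r$, the ring $H^*(Y;\Q)$ agrees with a polynomial ring on one class $x$ of degree $2$. By the Gysin sequence $A_Y$ agrees with $\Q[u,x]$ in these degrees. For $\CP^d$ the class $x$ comes from $M$, so its lift can be chosen $\sigma$-invariant. By duality $A_Y$ has no odd part, and
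\[
\begin{array}{c|c|c}
M_0&P_Y&T_Y\\\hline
\sphere{3}&(1+z)^2&\text{(not used)}\\
\CP^2&1+2z+2z^2+z^3&1+z^3\\
\CP^3&1+2z+3z^2+3z^3+2z^4+z^5&(1+z^2)(1+z^3)
\end{array}
\]

\subsection{A local system on the loop space}\label{sec:local}

We recall a construction from \cite{Atiyah}. For $\gamma\in\Lambda$, the covariant derivative $D$ on $\gamma^*TM$ is skew-adjoint. For $\lambda>0$ outside the spectrum of $|D|$, let $P^\lambda$ be the sum of the eigenspaces of $|D|$ with eigenvalue less than $\lambda$. Its dimension is congruent to $n$ modulo $2$. If $\lambda<\lambda'$, the complex structure $-D/|D|$ orients $P^{\lambda'}\ominus P^\lambda$. This identifies the orientation lines of all the $P^\lambda$, and they form a $\T$-equivariant local system $\cW$ with fiber $\Z$.

Time reversal anticommutes with $D$. We let $\sigma$ act on $\cW$ by its natural action on orientations multiplied by $(-1)^{(\dim P^\lambda-n)/2}$, which does not depend on $\lambda$. Over $M$ the system $\cW$ is equivariantly trivial.

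An equivariant system that is trivial over $M$ is determined by its monodromy on $\pi_1\Lambda=\pi_2M$. Since metric connections form an affine space, the monodromy of $\cW$ on a sphere depends only on the pullback of $TM$ to that sphere, that is, on $w_2$. Hence $\cW$ is trivial for $\sphere{3}$ and $\CP^3$. Moreover a homotopy equivalence $M\to M_0$ identifies $H^*_\T(\Lambda,M;\cW)$, together with the action of $\sigma$, with the same group for $M_0$.

\subsection{Properties of the critical manifolds}

For a critical manifold $(C,\ell)$, write the eigenvalues of $\ud\phi^\ell$ on $(\xi|_C,J)$ as $e^{-2\pi i\delta_1},\dots,e^{-2\pi i\delta_r}$ with $\delta_s\in[0,1)$. Exactly $k_C$ of the $\delta_s$ vanish.

\begin{thm}\label{thm:critical}
There are an integer $I\geq I_0$ and a sign $\varepsilon$, the latter depending only on $n$, such that the following holds for every critical manifold $(C,\ell)$.
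\begin{enumerate}
\item (index) Its Morse index is $\iota+2j$, where
\[j=j(C,\ell)=I\ell+\delta_1+\dots+\delta_r-I_0\]
is a non-negative integer. Moreover the orbifold bundle $\xi/\T$ has real first Chern class $I[\ud\alpha]$.
\item (orientation) The orientation system $o(N)$ is isomorphic to $\cW|_C$. If $C$ is invariant, $\sigma$ acts on the sections of $o(N)\otimes\cW$ by $\varepsilon(-1)^j$.
\item (cohomology) $A_C$ vanishes in odd degrees.
\item (counting) Summing over the critical manifolds,
\begin{align}
\sum_{(C,\ell)}z^{j(C,\ell)}P_C(z)&=\frac{P_Y(z)}{1-z^{I_0}},\label{eq:P}\\
\sum_{(C,\ell)\text{ invariant}}z^{j(C,\ell)}T_C(z)&=\frac{T_Y(z)}{1-z^{I_0}}.\label{eq:T}
\end{align}
\end{enumerate}
\end{thm}

We postpone the proof and first derive the two main theorems.

\section{The three-sphere}\label{sec:sphere}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Suppose that the action of $\T$ on $Y$ is not free.

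\medskip
\textbf{Step 1: No critical manifold is a circle.}
A circle is never invariant, so critical circles come in pairs with the same index. If $k_C=1$, then $C/\T$ is a sphere by Theorem \ref{thm:critical}(3). Let $f_0,f_1,f_2$ be the sums of $z^j$ over, respectively, the pairs of circles, the three-dimensional critical manifolds, and the $(Y,a)$ with $a\geq1$. Formula \eqref{eq:P}, divided by $1+z$, reads
\[\frac{2f_0}{1+z}+f_1+(1+z)f_2=\frac1{1-z}.\]
If $f_0\neq0$, the left side has a coefficient at least $2$ in the lowest degree occurring in $f_0$. Hence $f_0=0$ and
\begin{equation}\label{eq:once}
f_1+(1+z)f_2=\frac1{1-z}.
\end{equation}
In particular distinct critical manifolds have distinct indices, so all of them are invariant.

\medskip
\textbf{Step 2: The exceptional orbits fill lens spaces.}
By Step 1, every component of the fixed set of a nontrivial subgroup of $\T$ has dimension $3$. Two such components that meet are therefore equal, since both contain a component of the fixed set of the stabilizer of a common point. So the exceptional orbits fill finitely many disjoint three-manifolds, on each of which the stabilizer is constant.

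Let $C$ be one of them, with stabilizer $\Z_m$, $m\geq2$. It is a prequantization of the sphere $\Sigma=C/\T$ with Euler number $e=m\int_\Sigma\ud\alpha\geq1$, that is, the lens space $L_e^3=\sphere{3}/\Z_e$. The maps $\sigma$ and $\phi^{1/2m}$ generate a free action of $\Z_2\times\Z_2$ on $C$. By Smith's theorem a mod $2$ homology sphere has no such action \cite[Ch.~III]{Bredon}. Thus $e$ is even.

\medskip
\textbf{Step 3: The spectrum is a lattice.}
Let $\nu$ be the complex normal line bundle of $C$ in $Y$. The group $\Z_m$ acts faithfully on its fibers. So $X=Y/\T$ is a closed oriented four-manifold in which $\Sigma$ has normal bundle $\nu^{\otimes m}/\T$. Since $\xi|_C=(\xi\cap TC)\oplus\nu$, Theorem \ref{thm:critical}(1) gives
\[\Sigma\cdot\Sigma=m\Big(\frac{Ie}{m}-2\Big)=Ie-2m.\]
On the other hand $0\leq j(C,\frac1m)=\frac Im+\delta-2$ for some $\delta<1$, so $I>m$. As $e\geq2$, we get $\Sigma\cdot\Sigma>0$.

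The involution $\sigma$ of $X$ is free and preserves the orientation. The quotient has Euler characteristic $2$ and $b_1=0$, hence $b_2=0$. The signature is multiplicative under finite coverings, so $X$ has signature $0$. Since $b_2(X)=2$, the manifold $X$ cannot contain two disjoint surfaces of positive self-intersection. Therefore $C$ is the whole exceptional set.

The spectrum is thus $\frac1m\Z_{>0}$, with one critical manifold at each level $\frac hm$: it is $Y$ if $m$ divides $h$, and $C$ otherwise. Raising the level by $1$ raises $j$ by $I$. Multiplying \eqref{eq:once} by $1-z^I$ and setting $z=1$ gives $I=(m-1)+2$. At the level $\frac hm$ at most one $\delta_s$ is nonzero, so
\[j=\Big\lceil\frac{hI}m\Big\rceil-2=h+\Big\lceil\frac hm\Big\rceil-2.\]
The index is therefore $2$ at the level $\frac1m$, it is $4$ at the level $\frac2m$, and it is at least $6$ at all higher levels.

\medskip
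\textbf{Step 4: Computation of the selector.}
Let $G=\Z_2\subset\T$, use coefficients in $\F_2$, and let $t$ generate $H^1(BG)$. For the round metric the first critical manifold $Y_0=\sphere{2}\times\sphere{3}$ has index $2$ and the next one has index $6$. Hence $H^i_G(\Lambda,M)\simeq H^{i-2}(Y_0/G)$ for $i\leq4$. Let $U$ generate $H^2_G(\Lambda,M)$. Since $Y_0$ is simply connected, $t^2\neq0$ on $Y_0/G$, so the class $\kappa=Ut^2$ is nonzero.

By Step 3 we have $H^4_G(\Lambda,\Lambda^{\leq2/m})=0$, which gives $c(\kappa)\leq\frac2m$. For the lower bound, the Thom isomorphism identifies $H^*_G(\Lambda^{\leq1/m},M)$ with the shifted cohomology of $C/G=L^3_{2e}$. As $4$ divides $2e$, the class $t$ on this lens space lifts to $\Z_4$. Its Bockstein $t^2$ therefore vanishes there, and $c(\kappa)>\frac1m$. The selector lies in $\frac1m\Z$, so
\[c(\kappa)=\frac2m.\]

\medskip
\textbf{Step 5: Conclusion.}
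It follows that the restriction of $\kappa$ to $(\Lambda^{\leq2/m},M)$ is the image of the only nonzero element of $H^4_G(\Lambda^{\leq2/m},\Lambda^{<2/m})$, the Thom class $\Theta$.

The doubling map $\rho_2$ identifies $\Lambda$, with the trivial action of $G$, with the fixed set $\Lambda^G$. Take $\gamma$ in $(C,\frac1m)$ and a $G$-invariant negative disk of dimension $4$ at $\rho_2(\gamma)$. Its fixed part is the image of a negative disk at $\gamma$, so it has dimension $2$. The restriction of $\Theta$ to this fixed disk, relative to its boundary, is $t^2$ times the generator. Hence $\rho_2^*\Theta\neq0$ on $(\Lambda^{\leq1/m},\Lambda^{<1/m})$. Since $\Lambda^{<1/m}$ retracts by deformation onto $M$, we get $\rho_2^*\kappa\neq0$, and so $\rho_2^*U\neq0$.

But the homology of $(\Lambda,M)$ vanishes below degree $2$, and $H_2(\Lambda,M;\Z)\simeq\Z$ is generated by $\pi_2(\Omega M)$. On based loops $\rho_2$ is the squaring map, which multiplies $\pi_2$ by $2$. Therefore $\rho_2^*U=0$, a contradiction.
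\end{proof}

\section{Complex projective spaces}\label{sec:projective}

In this section $M_0=\CP^d$ with $d\in\{2,3\}$. The right sides of \eqref{eq:P} and \eqref{eq:T} start with $1+2z$ and $1+0z$ respectively. In particular there is exactly one critical manifold $(C_1,\ell_1)$ with $j=0$, and it is invariant.

\subsection{The critical manifold of lowest index}

\begin{lem}\label{lem:lowest}
We have $k_{C_1}\geq3$. If $C_1=Y$, then the metric is Zoll.
\end{lem}

\begin{proof}
The space $A^2_{C_1}$ contains $u\neq0$ and has dimension at most $2$ by \eqref{eq:P}. Suppose that its dimension is $1$. Then exactly one critical manifold has $j=1$, so it is invariant. Both it and $C_1$ contribute $1$ to the coefficient of $z$ in \eqref{eq:T}, which is impossible.

So $\dim A^2_{C_1}=2$, which forces $k_{C_1}\geq2$, and no critical manifold has $j=1$. By \eqref{eq:T} the trace of $\sigma$ on $A^2_{C_1}$ is $0$. If $k_{C_1}=2$, the Lefschetz number of $\sigma$ on $C_1/\T$ would be $1+0+1$, although $\sigma$ has no fixed point.

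If $C_1=Y$, then $\ell_1$ is an integer and $I\ell_1=I_0$, so $I=I_0$. The critical manifolds $(Y,a)$ then account for the whole right side of \eqref{eq:P}. There are no others, so the action of $\T$ is free.
\end{proof}

For $d=2$ we have $k_Y=3$, and Lemma \ref{lem:lowest} proves Theorem \ref{thm:projective} in this case.

\subsection{The case of $\CP^3$}

Now $k_Y=5$. Given a critical manifold $(C,\ell)$, we denote by $(C^{(a)},a\ell)$ the one that contains its image under $\rho_a$.

\begin{lem}\label{lem:twisted}
Every critical manifold $(C,\ell)$ is invariant, $k_C$ is odd, and $\sigma$ acts trivially on $A_C/uA_C$. Moreover, for all $a\geq1$,
\begin{equation}\label{eq:parity}
j(C^{(a)},a\ell)+1\equiv a\big(j(C,\ell)+1\big)\pmod2.
\end{equation}
\end{lem}

\begin{proof}
Let $\cE$ be the rational local system on $\Lambda$ with monodromy $-1$ on $\pi_1\Lambda=\Z$. We make it equivariant by requiring that it be trivial over $M$. On the connected double cover of $\Omega M$, the deck transformation is a translation in a connected H-space, so it acts trivially in cohomology. Hence $H^*(\Omega M;\cE)=0$. By the Serre spectral sequence, $H^*(\Lambda;\cE)$ and $H^*_\T(\Lambda;\cE)$ vanish too.

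The map $\pi_1C\to\pi_1\Lambda$ is zero for every $C$. If $k_C\geq1$, this holds because $H^1(C;\Q)=0$ by the Gysin sequence. For circles it holds because $\T$-orbits are contractible in $\Lambda$. So $\cE|_C$ is trivial. Since $\cW$ is trivial, so is $o(N)$.

Put $F_\ell=H^*_\T(\Lambda^{\leq\ell};\cE)\simeq H^{*+1}_\T(\Lambda,\Lambda^{\leq\ell};\cE)$. The critical manifolds contribute to the latter group in odd degrees only. For $\ell'$ slightly smaller than $\ell$ we thus have exact sequences
\[0\to F_\ell\to F_{\ell'}\to\bigoplus_{(C,\ell)}A_C\,\Theta_C\to0,\]
where $\Theta_C$ is the Thom class with coefficients in $\cE$. So $F_\ell$ has finite codimension in $F_0=H^*(M;\Q)[u]$, and it is a free $\Q[u]$-module of rank $4$. It follows that $H^*(\Lambda^{\leq\ell};\cE)=F_\ell/uF_\ell$ has dimension $4$ and lies in even degrees.

Since $\sigma$ acts freely on the critical sets of positive level, its Lefschetz number on this space does not depend on $\ell$. It equals $4$ for $\ell=0$. Hence the involution $\sigma$ is the identity on $F_\ell/uF_\ell$ for every $\ell$. By the exact sequence it is the identity on $\bigoplus(A_C/uA_C)\Theta_C$. So each $C$ is invariant, $\sigma\Theta_C=\Theta_C$, and $\sigma$ is trivial on $A_C/uA_C$.

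The Lefschetz number of $\sigma$ on $A_C$ is then $\sum_i(-1)^i\dim(u^iA_C/u^{i+1}A_C)$, which is the number of Jordan blocks of $u$ of odd size. This number is zero, and the largest block has size $k_C+1$. Thus $k_C$ is odd.

Finally, let $\eta(C,\ell)$ be the sign by which $\sigma$ acts on the sections of $\cE|_C$. From $\sigma\Theta_C=\Theta_C$ and Theorem \ref{thm:critical}(2) we get $\eta(C,\ell)=\varepsilon(-1)^{j(C,\ell)}$. The map $\rho_a$ commutes with $\sigma$, and $\rho_a^*\cE\simeq\cE^{\otimes a}$, so $\eta(C^{(a)},a\ell)=\eta(C,\ell)^a$. All this applies to the standard metric, whose double geodesics have $j=3$ and $\eta=1$. Therefore $\varepsilon=-1$, and \eqref{eq:parity} follows.
\end{proof}

The next proof uses a classical localization argument (compare \cite[Ch.~VII]{Bredon}).

\begin{lem}\label{lem:positive}
Every $T_C$ has non-negative coefficients. Consequently no critical manifold has $j\equiv1\pmod3$.
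\end{lem}

\begin{proof}
The second statement follows from the first, because $T_C(0)=1$ and the series $(1+z^2)(1+z^3)/(1-z^3)$ has no exponent congruent to $1$ modulo $3$.

The first statement is clear for $C=Y$, and for $k_C=1$, where $T_C=1+z$. If $k_C=3$, Lemma \ref{lem:twisted} gives
\[T_C=1+(1-b)(z+z^2)+z^3,\qquad b=\dim H^2(C;\Q).\]
We must show that $b\leq1$. Some subgroup $\Z_p\subset\T$ of prime order fixes $C$. The component of its fixed set containing $C$ is a critical manifold different from $Y$. By Lemma \ref{lem:twisted} it has $k\leq3$, so it equals $C$.

Let $\T$ act by $\phi^t$ and use coefficients in $\F_p$. The even cohomology of $Y$ is generated by the class $x$ coming from $M$. As $Y$ is simply connected, $x$ lifts to $\tilde x\in H^2_\T(Y;\Z)$. By the Gysin sequence, $u$ and $\tilde x$ generate the even part of $H^*_\T(Y)$. We have $H^2(C\times B\Z_p;\Z)=H^2(C;\Z)\oplus\Z_pu$. After subtracting a multiple of $u$, we may thus assume that $\tilde x$ restricts to $x\otimes1$ on $C\times B\Z_p$.

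The space $C\times B\Z_p$ is a circle bundle over the Borel construction of $C$, with Euler class $pu=0$. So $H^*_\T(C)$ injects into $H^*(C\times B\Z_p)$, and comparing Poincar\'e series gives $\dim H^{2i}_\T(C)=\dim H^{\mathrm{even}}(C)$ for large $i$. Outside the fixed set of $\Z_p$ the stabilizers have order prime to $p$, so $H^{2i}_\T(Y)\to H^{2i}_\T(C)$ is onto for large $i$. Its image is spanned by the classes $x^s\otimes u^{i-s}$. Counting dimensions, $H^{\mathrm{even}}(C;\F_p)$ is spanned by the powers of $x$. Hence $b\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:projective} for $\CP^3$]
Suppose that the metric is not Zoll. By Lemmas \ref{lem:lowest} and \ref{lem:twisted} we have $k_{C_1}=3$. So exactly two of the $\delta_s$ of $(C_1,\ell_1)$ are nonzero, say $\delta_1$ and $\delta_2$. Theorem \ref{thm:critical}(1) and $j(C_1,\ell_1)=0$ give
\[j(C_1^{(a)},a\ell_1)=3(a-1)-\Delta_a,\qquad\Delta_a=\lfloor a\delta_1\rfloor+\lfloor a\delta_2\rfloor.\]
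By \eqref{eq:parity}, each $\Delta_a$ is even. This sequence starts at $0$, is unbounded, and increases by at most $2$ at each step. So $\Delta_a=2$ for some $a$. The corresponding critical manifold has $j\equiv1\pmod3$, which contradicts Lemma \ref{lem:positive}.
\end{proof}

\section{Computation of the indices and orientations}\label{sec:index}

\begin{proof}[Proof of Theorem \ref{thm:critical}(1) and (2)]\

\textbf{Step 1: Two presentations of one quadratic form.}
Let $V\to Y$ be the oriented Euclidean bundle with fiber $v^\perp$. Write a vector of $\xi$ as $z=p+iq$, where $q$ is its horizontal part and $p$ its vertical part. This gives an isomorphism $\Xi_0:\xi\to V\otimes\C$ under which $\ud\alpha(z,z')=\langle iz,z'\rangle$ and $\sigma$ acts by $z\mapsto-\bar z$.

The vertical subbundle is Lagrangian. So there is a unique unitary isomorphism $\Xi_1:(\xi,J)\to V\otimes\C$ that restricts on it to a positive symmetric automorphism of $V$. The map $\Xi_1\Xi_0^{-1}$ has the form $(p,q)\mapsto(K(p+Lq),K^{-1}q)$, with $K$ positive symmetric and $L$ symmetric. Interpolating $(K,L)$ linearly, we join $\Xi_0$ to $\Xi_1$ by symplectic isomorphisms $\Xi_s$, under all of which $\sigma$ acts by $z\mapsto-\bar z$.

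Let $\nabla$ be the Lie derivative along the flow and $D$ the covariant derivative. Through $\Xi_s$ we have $\nabla=D-iS_s$, where $S_s$ is a field of symmetric endomorphisms over $Y$. The field $S_1$ is Hermitian. The Jacobi equation gives $S_0(p+iq)=p+iRq$, with $R$ the curvature operator. On sections of $\xi$ along an orbit of $C$, parametrized by $\R/\ell\Z$, consider
\[B(z)=\int\ud\alpha(z,\nabla z)=\int\langle z,-iDz-S_sz\rangle.\]
For $s=0$ this equals $Q(q)-\int|p-Dq|^2$, where $Q(q)=\int|Dq|^2-\langle Rq,q\rangle$ is the index form on normal fields. We may take $N$ to be the negative space of $Q$.

The kernel of $B$ has constant dimension $2k_C$. Replacing $S_s$ by $S_s-\epsilon$, for a small $\epsilon>0$, gives forms $B_s$ that are nondegenerate for all $s$ and all points of $C$.

\medskip
\textbf{Step 2: Finite-dimensional reduction.}
In this proof $P^\lambda$ is the space of Section \ref{sec:local} for $V$ instead of $TM$. The omitted summand $\R\dot\gamma$ contributes to $\cW$ a trivial factor, on which $\sigma$ acts by a sign independent of $(C,\ell)$.

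The operator $(-iD-S_s+\epsilon)^{-1}$ has norm $O(1/\lambda)$ on the orthogonal complement of $P^\lambda\otimes\C$. So for all large $\lambda$ the restriction of $B_s$ to $P^\lambda\otimes\C$ is nondegenerate, with uniformly bounded inverse. Its maximal negative subspaces form a contractible set. Their orientation line $o^\lambda$ is therefore well defined, and by continuity it does not depend on $s$.

For $s=0$, a maximal negative subspace is obtained by letting $p$ range over $P^\lambda$ and $q$ over the projection of $N$ to $P^\lambda$. Thus $o^\lambda=o(N)\otimes o(P^\lambda)$. For $s=1$ the form is Hermitian. Its negative space is complex, of complex dimension $\frac12(\ind+\dim P^\lambda)$, and this trivializes $o^\lambda$.

Let $\lambda'>\lambda$ and $F=P^{\lambda'}\ominus P^\lambda$. The $B_s$-orthogonal complement of $P^\lambda\otimes\C$ in $P^{\lambda'}\otimes\C$ is a graph over $F\otimes\C$. On it $B_s$ differs from $\int\langle z,-iDz\rangle$ by a uniformly bounded form. Hence $o^{\lambda'}=o^\lambda\otimes o(F^-)$, where $F^\pm$ are the positive and negative spaces of $-iD$ in $F\otimes\C$. For $s=1$ this respects the complex orientations. For $s=0$ the added negative directions are the vectors $p\in F$, and their projection to $F^-$ along $F^+$ carries $-D/|D|$ to $i$. So the trivializations for different $\lambda$ glue to a trivialization of $o(N)\otimes\cW$.

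\medskip
\textbf{Step 3: The action of $\sigma$.}
Time reversal preserves every $B_s$, and it is antilinear. It therefore multiplies the complex orientation by $(-1)^{(\ind+\dim P^\lambda)/2}$. The normalization in Section \ref{sec:local} cancels the dependence on $\dim P^\lambda$. What remains is $(-1)^{(\ind+r)/2}$ times a sign that does not depend on $(C,\ell)$ or on the metric. This proves (2).

\medskip
\textbf{Step 4: The index.}
Fix an orbit of $C$. For $\tau\in[0,1]$, write the eigenvalues of the holonomy of the unitary connection $D-i\tau S_1$ as $e^{2\pi i\theta_s(\tau)}$, with $\theta_1,\dots,\theta_r$ continuous. For $\tau=0$ the holonomy lies in $\mathrm{SO}(r)$, so we can choose the family $\theta_s(0)\in(-1,1)$ symmetric about $0$. Taking determinants gives $\sum\theta_s(1)=\frac1{2\pi}\int_0^\ell\tr_\C S_1$.

The eigenvalues of $-iD-\tau S_1$ are the numbers $\frac{2\pi}\ell(h-\theta_s(\tau))$ with $h\in\Z$. So the complex dimension of the negative space of Step 2 increases by $\sum\lceil\theta_s(1)\rceil-\sum\lceil\theta_s(0)\rceil$ from $\tau=0$ to $\tau=1$. At $\tau=0$ this dimension is $\frac12(\dim P^\lambda-\dim\ker D)$, while $\sum\lceil\theta_s(0)\rceil=\frac12(r-\dim\ker D)$. Hence
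\[\ind=2\sum_s\lceil\theta_s(1)\rceil-r,\qquad\lceil\theta_s(1)\rceil=\theta_s(1)+\delta_s.\]

Since $\phi^1=\mathrm{id}$, the continuous function $v\mapsto\frac1{2\pi}\int_0^1\tr_\C S_1(\phi^tv)\,\ud t$ takes integer values. Call this constant $I$. As $\ell$ is rational, averaging along the orbit gives $\sum\theta_s(1)=I\ell$. This proves the formula for $j$ and shows that $j$ is an integer.

The function $\tr_\C S_1-2\pi I$ has mean zero on every orbit, so it is the derivative along the flow of a smooth function. Thus $\det_\C\xi$ is equivariantly isomorphic to $Y\times\C$ with weight $I$. The connection $\ud-2\pi iI\alpha$ descends to $Y/\T$ and has Chern form $I\,\ud\alpha$.

It remains to see that $j\geq0$. For $\CP^d$ this holds because the indices are odd. For $\sphere{3}$ they are even. A critical manifold of index $0$ would create a new component of the sublevel set, which disk bundles of rank at least $2$ cannot join to the others, whereas $\Lambda$ is connected. Finally, $j(Y,1)\geq0$ means that $I\geq I_0$.
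\end{proof}

\section{Cohomology of the critical manifolds}\label{sec:cohomology}

Here the cohomology of subsets of $\Lambda$ is twisted by $\cW$. By Theorem \ref{thm:critical}(2), each critical manifold contributes its untwisted cohomology, shifted by its index. Part (3) is the perfectness theorem of \cite{RW}, and we include a proof adapted to these coefficients.

We will use the following description twice. If a circle action on a space $C$ is precomposed with multiplication by $a$, the new Borel construction is homotopy equivalent to a circle bundle over $(C\times_\T E\T)\times B\T$. Its Euler class is $u_1-au$, where $u_1$ and $u$ are the standard classes of the two factors.

Apply this to the standard metric on $M_0$. Its space of oriented geodesics has torsion-free cohomology in even degrees, so $u_1-au$ is not a zero divisor. Hence all its critical manifolds have even equivariant cohomology over $\Z$. By Section \ref{sec:local},
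\begin{equation}\label{eq:vanishing}
H^i_\T(\Lambda,M)=0\quad\text{for }i\equiv n\pmod2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:critical}(3)]
Fix $(C,\ell)$. Take a prime $p$ so large that $H^*(Y/\T;\Z)$ has no $p$-torsion, and that $p$ does not divide the order of any stabilizer in $Y$ or in the critical set of level $\ell$. We use coefficients in the localization $\Z_{(p)}$.

\medskip
\textbf{Step 1: The sublevel sets below a full period.}
Let $a$ be a positive integer prime to $p$, and put $w=2Ia-\iota+1$, so that $w\equiv n\pmod2$. For any critical manifold $(C',\ell')$, Theorem \ref{thm:critical}(1) gives
\[\ind(C',a+\ell')=2Ia+\ind(C',\ell')\]
and, if $\ell'<a$,
\[\ind(C',a-\ell')+2k_{C'}=2Ia-\ind(C',\ell').\]

By the second relation, the ordinary cohomology of $(\Lambda^{<a},M)$ vanishes above degree $w$, and $H^w_\T(\Lambda^{<a},M)$ is a torsion group. By the first relation, the critical manifolds above the level $a$ have index at least $w+1$. The manifold $(Y,a)$ contributes $H^*(Y/\T)$, which is free and lies in degrees of parity opposite to $w$. Hence $H^w_\T(\Lambda,\Lambda^{<a})=0$, and $H^{w+1}_\T(\Lambda,\Lambda^{<a})$ is torsion-free.

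With \eqref{eq:vanishing}, the exact sequence of the triple shows that $H^w_\T(\Lambda^{<a},M)=0$, and that the restriction $H^{w-1}_\T(\Lambda,M)\to H^{w-1}_\T(\Lambda^{<a},M)$ is onto. By the Gysin sequence, multiplication by $u$ maps onto $H^i_\T(\Lambda^{<a},M)$ for $i>w$. So in large degrees this group vanishes for $i\equiv n$, and consists of restrictions from $(\Lambda,M)$ otherwise. If $a<a'$ are both prime to $p$, it follows that
\begin{equation}\label{eq:window}
H^i_\T(\Lambda^{<a'},\Lambda^{<a})=0\quad\text{for all large }i\equiv n\pmod2.
\end{equation}

\medskip
\textbf{Step 2: The $p$-th iterates.}
For $p$ large we can choose $a<p\ell<a'$ prime to $p$, such that $\ell$ is the only point of the spectrum in $[a/p,a'/p]$. We have $\fix\phi^{p\ell}=\fix\phi^\ell$. At the other levels in $[a,a')$ no closed geodesic is a $p$-th iterate. There the stabilizers have order prime to $p$, so the equivariant cohomology vanishes in large degrees. Thus \eqref{eq:window} implies that the equivariant cohomology of $(C,p\ell)$ vanishes in large odd degrees.

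Let $A=H^*(C/\T;\Z_{(p)})$, which is the equivariant cohomology of $(C,\ell)$. By the circle bundle description, $A^{\mathrm{odd}}[u]/(u_1-pu)$ injects into the equivariant cohomology of $(C,p\ell)$. This module surjects onto $\big(A^{\mathrm{odd}}/(p,u_1)\big)[u]$, so $A^{\mathrm{odd}}=(p,u_1)A^{\mathrm{odd}}$. Since $u_1$ is nilpotent, Nakayama's lemma gives $A^{\mathrm{odd}}=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:critical}(4)]
By (1) and (3), all rational contributions of the critical manifolds lie in degrees of the same parity. So $H^*_\T(\Lambda,M;\cW\otimes\Q)$ is their direct sum, as a graded representation of $\sigma$. The coefficient of $z^i$ on the left of \eqref{eq:P} is therefore the dimension of this group in degree $\iota+2i$. Non-invariant critical manifolds contribute nothing to traces. By (2), the coefficient of $z^i$ on the left of \eqref{eq:T} is $\varepsilon(-1)^i$ times the trace of $\sigma$ in that degree.

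By Section \ref{sec:local}, both series can be computed with the standard metric on $M_0$. Its critical manifolds are copies of its unit tangent bundle with $j=0,I_0,2I_0,\dots$, which gives \eqref{eq:P} and \eqref{eq:T}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Abouzaid} M.~Abouzaid, \emph{Symplectic cohomology and Viterbo's theorem}, in Free loop spaces in geometry and topology, Eur. Math. Soc., 2015.

\bibitem{Arlove} P.-A.~Arlove, \emph{Contact non-squeezing in various closed prequantizations}, arXiv:2409.10334.

\bibitem{Atiyah} M.~F.~Atiyah, \emph{Circular symmetry and stationary-phase approximation}, Ast\'erisque \textbf{131} (1985).

\bibitem{Besse} A.~L.~Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{Bredon} G.~E.~Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem{Duistermaat} J.~J.~Duistermaat, \emph{On the Morse index in variational calculus}, Adv. Math. \textbf{21} (1976).

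\bibitem{FPR} M.~Fraser, L.~Polterovich and D.~Rosen, \emph{On Sandon-type metrics for contactomorphism groups}, arXiv:1207.3151.

\bibitem{GGM} V.~L.~Ginzburg, B.~Z.~G\"urel and M.~Mazzucchelli, \emph{On the spectral characterization of Besse and Zoll Reeb flows}, Ann. Inst. H. Poincar\'e C \textbf{38} (2021).

\bibitem{Givental} A.~B.~Givental, \emph{Nonlinear generalization of the Maslov index}, Adv. Soviet Math. \textbf{1} (1990).

\bibitem{GG} D.~Gromoll and K.~Grove, \emph{On metrics on $S^2$ all of whose geodesics are closed}, Invent. Math. \textbf{65} (1981).

\bibitem{Klingenberg} W.~Klingenberg, \emph{Lectures on closed geodesics}, Springer, 1978.

\bibitem{McCleary} J.~McCleary, \emph{Homotopy theory and closed geodesics}, Lecture Notes in Math. \textbf{1418}, Springer, 1990.

\bibitem{RW} M.~Radeschi and B.~Wilking, \emph{On the Berger conjecture for manifolds all of whose geodesics are closed}, Invent. Math. \textbf{210} (2017).

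\bibitem{Sandon} S.~Sandon, \emph{Contact homology, capacity and non-squeezing in $\R^{2n}\times S^1$ via generating functions}, Ann. Inst. Fourier \textbf{61} (2011).

\bibitem{Uebele} P.~Uebele, \emph{Symplectic homology of some Brieskorn manifolds}, Math. Z. \textbf{283} (2016).

\bibitem{Wadsley} A.~W.~Wadsley, \emph{Geodesic foliations by circles}, J. Differential Geom. \textbf{10} (1975).

\bibitem{Wilking} B.~Wilking, \emph{Index parity of closed geodesics and rigidity of Hopf fibrations}, Invent. Math. \textbf{144} (2001).

\bibitem{Ziller} W.~Ziller, \emph{Geometry of the Katok examples}, Ergodic Theory Dynam. Systems \textbf{3} (1983).

\end{thebibliography}

\end{document}
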